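\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand\be{\beta}
\newcommand\de{\delta}
\newcommand\ka{\kappa}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\dd{\,\mathrm d}
\newcommand\ee{\mathrm e}
\newcommand\ii{\mathrm i}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\DD{\mathbb D}
\newcommand\EE{\mathbf E}
\newcommand\one{\mathbf 1}
\newcommand\cE{\mathcal E}
\newcommand\cU{\mathcal U}
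\newcommand\Fl{\operatorname{Fl}}
\newcommand\dbar{\bar\partial}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Number Rigidity at the Edge of the Coulomb Gas]{Number Rigidity at the Edge of the Two-Dimensional Coulomb Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Coulomb gas with quadratic confinement at any inverse temperature $\be>0$. We show that every local limit at the edge of the droplet is number rigid and satisfies DLR equations with an explicit potential. This answers a question of Lebl\'e \cite{L}, who obtained these properties in the bulk. We also show that smooth linear statistics have bounded fluctuations at all scales and all locations, the edge included. The proof combines the averaging argument used in \cite{GGLL} for the stochastic Airy operator with maximum principles for the electric field.
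\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the boundary of the two-dimensional Coulomb gas, also called the one-component plasma. Given $\be>0$, this is the random vector $(z_1,\ldots,z_N)\in\CC^N$ with density
\begin{align}
\label{Equation: Gas}
p_N(z_1,\ldots,z_N):=\frac1{Z_N}\prod_{i<j}|z_i-z_j|^\be\prod_{i=1}^N\ee^{-\be|z_i|^2/2}.
\end{align}
For $\be=2$ these are the eigenvalues of a complex Ginibre matrix. For even integers $\be$, the density is the squared modulus of a Laughlin wave function.

When $N$ is large, the particles fill the disc of radius $\sqrt N$, called the droplet, with density $1/\pi$. We observe them from a boundary point of the droplet, without rescaling. The resulting limits are the planar counterparts of the Airy-$\be$ process. They have been studied in physics as models for the edge of a fractional quantum Hall fluid \cite{CFTW,CSA}.

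We prove that every such limit is number rigid: the configuration outside a bounded set determines how many points lie inside. We also identify the conditional law of these points. Both results rest on an estimate for the finite gas, which says that a smooth linear statistic differs from its equilibrium value by $O(1)$, whatever the size and position of its support. The precise statements are Theorems \ref{Theorem: Main} and \ref{Theorem: Variance}.

\subsection{Previous Results}

Ghosh and Peres \cite{GP} introduced number rigidity and established it for the bulk Ginibre process; see also Holroyd and Soo \cite{HS}. For $\be=2$ the edge process is determinantal and explicit \cite{FH,AKM}, and the fluctuations of macroscopic linear statistics are known \cite{RV,AHM}.

For general $\be$, most of the theory concerns the bulk. Central limit theorems were proved in \cite{LS,BBNY,S}. The test functions in \cite{LS} may cross the edge if they live on the macroscopic scale. Armstrong and Serfaty \cite{AS} proved local laws down to the microscopic scale, at points whose distance from the edge is at least a positive power of $N$. Building on this, Lebl\'e \cite{L} proved number rigidity and the Dobrushin--Lanford--Ruelle (DLR) equations for limits taken at distance of order $\sqrt N$ from the edge.

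Near the edge, the results known to us for fixed $\be\neq2$ are upper bounds on the density. Ameur \cite{A} bounded the distance of the outermost particle from the droplet. Thoma \cite{T1,T2} bounded the density everywhere and showed that it decays outside the droplet. His bounds imply that edge limits exist along subsequences, but they do not exclude that these limits are empty. Two-sided estimates up to the edge are available when $\be$ grows at least like $\log N$ \cite{AR}. Among the open questions of \cite{L}, under the heading ``Edge behavior,'' Lebl\'e asks for a description of the edge limits and for their DLR equations. As far as we know, this has remained open.

Our approach to rigidity comes from the work of Gaudreau Lamarre, Ghosal, Li and Liao \cite{GGLL} on the Airy-$\be$ process, which in turn adapts an argument of \cite{HS}. Their observation is that the variances of the linear statistics in the Ghosh--Peres method need not vanish. It is enough that they stay bounded and that distant scales decorrelate, because one can then average over scales. In \cite{GGLL} both properties are read off from a Feynman--Kac formula. No such formula is available for \eqref{Equation: Gas}. We obtain decorrelation from the invariance of the limit under translations along the edge, and we obtain boundedness from a new moment bound on the electric field.

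Several other ingredients are borrowed. Lemma \ref{Lemma: Particles} uses the subharmonicity of weighted polynomials, as in \cite{A,AR}, and the density bound it contains is due to Thoma. The barrier in Lemma \ref{Lemma: Interior} is modeled on the nondegeneracy argument for obstacle problems \cite{PSU}. Lemma \ref{Lemma: Riesz} is M.~Riesz's proof of the conjugate function theorem for even exponents. Ward identities and harmonic extensions are used as in \cite{AHM}, and the passage to the DLR equations follows \cite{DHLM,L}.

\subsection{Open Problems}

Our results hold for every subsequential limit, but we do not show that there is only one.

\begin{problem}
For $\be\neq2$, does the edge process converge along the full sequence?
\end{problem}

The proof uses rotational symmetry and the quadratic form of the confinement.

\begin{problem}
Do Theorems \ref{Theorem: Main} and \ref{Theorem: Variance} extend to regular boundary points for general confining potentials, and to hard walls?
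\end{problem}

Theorem \ref{Theorem: Variance} gives the size of the fluctuations, but not their law.

\begin{problem}
Do mesoscopic linear statistics centered on the edge satisfy a central limit theorem for every $\be>0$?
\end{problem}

\subsection{Organization}

Section \ref{Section: Main Result} defines the edge limits and states the results. Section \ref{Section: Outline} reduces the proof to a list of lemmas, and Section \ref{Section: Technical} supplies the remaining proofs.

\section{Setup and Main Result}
\label{Section: Main Result}

\subsection{The Coulomb Gas and its Edge}

We write $\DD(z,r)$ for the open disc with center $z$ and radius $r$, and $\mathrm dz$ for area measure. Put
\[a:=\sqrt N,\qquad D:=\{|z|\leq a\},\qquad\Pi_N:=\sum_{i=1}^N\de_{z_i},\qquad\si_N:=\pi^{-1}\one_D\dd z.\]
The fluctuation of a test function $f$ is
\[\Fl_N(f):=\int f\dd(\Pi_N-\si_N).\]
A point process is a random locally finite integer-valued measure on $\CC$. Such measures carry the vague topology.

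\begin{definition}
An \emph{edge limit} is a point process $\Pi$ that is the limit in law of
\[\widetilde\Pi_N:=\sum_{i=1}^N\de_{z_i-a}\]
along a subsequence $N\to\infty$.
\end{definition}

Edge limits exist by \cite{T1}, or by Lemma \ref{Lemma: Particles} below. Seen from the point $a$, the measure $\si_N$ converges to
\[\si:=\pi^{-1}\one_{\{\Re w<0\}}\dd w.\]

Fix a smooth function $\chi:\CC\to[0,1]$ that equals $1$ on $\DD(0,\frac12)$ and is supported in $\DD(0,1)$. For a bounded Borel set $B$ and $k\in\mathbb N$, define
\begin{multline}
\label{Equation: Potential}
V_B^k(w):=(\Re w)_+^2+\int\chi(2^{-k}v)\log\Big|1-\frac wv\Big|\dd\si(v)\\
-\int_{B^c}\chi(2^{-k}v)\log\Big|1-\frac wv\Big|\dd\Pi(v).
\end{multline}
This depends on $\Pi$ only through its restriction $\Pi|_{B^c}$.

\subsection{Main Result}

\begin{theorem}
\label{Theorem: Main}
Let $\be>0$ and let $\Pi$ be an edge limit.
\begin{enumerate}
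\item Let $B\subset\CC$ be a Borel set such that $\Pi(B)<\infty$ almost surely. There is a deterministic measurable function $F_B$ such that, almost surely,
\begin{align}
\label{Equation: Rigidity}
\Pi(B)=F_B\big(\Pi|_{B^c}\big).
\end{align}
\item Let $B$ be a bounded Borel set. Almost surely, the series $\sum_k(V_B^{k+1}-V_B^k)$, started at a sufficiently large $k$, converges uniformly on $B$; let $V_B:=\lim_kV_B^k$. Given $\Pi|_{B^c}$, the $n=F_B(\Pi|_{B^c})$ points in $B$, listed in random order, have a density on $B^n$ proportional to
\begin{align}
\label{Equation: DLR}
\prod_{i<j}|w_i-w_j|^\be\prod_{i=1}^n\ee^{-\be V_B(w_i)}.
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}
The intensity of $\Pi$ is at most $C\ee^{-\be(\Re w)_+^2/2}$ by Lemma \ref{Lemma: Particles}. Part (1) therefore covers all bounded sets, and also unbounded sets such as $\{|\Im w|\leq c,\ \Re w\geq-c\}$. The density \eqref{Equation: DLR} is positive almost everywhere. Thus the number of points is the only rigid quantity, and $\Pi$ is tolerant in the sense of \cite{GP}.
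\end{remark}

The main estimate is the following.

\begin{theorem}
\label{Theorem: Variance}
For every $\be>0$ there is a constant $C$ such that
\[\EE\Big[\Fl_N\big(f(\tfrac{\cdot-z_0}R)\big)^2\Big]\leq C\|f\|_{C^3}^2\]
for all $N\geq1$, $z_0\in\CC$, $R\geq1$, and all real $f\in C^3(\CC)$ supported in $\DD(0,1)$.
\end{theorem}

\begin{remark}
By Fatou's lemma, every edge limit satisfies
\begin{align}
\label{Equation: Limit Variance}
\EE\bigg[\Big(\int f(w/R)\dd(\Pi-\si)(w)\Big)^2\bigg]\leq C\|f\|_{C^3}^2,\qquad R\geq1.
\end{align}
In particular, edge limits are not empty: they fill the left half-plane with density $1/\pi$.
\end{remark}

\section{Proof Outline}
\label{Section: Outline}

We now give the structure of the argument. The lemmas stated here are proved in Section \ref{Section: Technical}.

\begin{notation}
Constants $C$ depend only on $\be$ and on the fixed cutoff functions. Constants $C_p$ may also depend on $p$. They never depend on $N$, and their values may change between occurrences. We write $\|\cdot\|$ for the $L^2$ norm of a random variable, and $\partial,\dbar$ for the Wirtinger derivatives. We set
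\[\de(z):=(|z|-a)_+\qquad\text{and}\qquad\om(z):=\ee^{-\be\de(z)^2/4}.\]
\end{notation}

\subsection{Step 1 - Averaging over Scales: A Sufficient Condition}

Let $\theta_y$ denote the translation of configurations by $\ii y$, for $y\in\RR$. The next lemma is a version of the sufficient condition of \cite{GGLL} in which a symmetry takes the place of the covariance estimate.

\begin{lemma}
\label{Lemma: Condition}
Let $\Pi$ be a point process whose law is invariant under every $\theta_y$. Let $f_n$ be uniformly bounded, continuous, compactly supported real functions that converge pointwise to $1$. Let $c_n\in\RR$ and $T_n:=\int f_n\dd\Pi-c_n$. Suppose that
\[\sup_n\|T_n\|<\infty\qquad\text{and}\qquad\lim_{n\to\infty}\|T_n\circ\theta_y-T_n\|=0\quad\text{for every }y\in\RR.\]
Then \eqref{Equation: Rigidity} holds for every Borel set $B$ with $\Pi(B)<\infty$ almost surely.
\end{lemma}

Let us see how this lemma and Theorem \ref{Theorem: Variance} give Theorem \ref{Theorem: Main}(1). The gas is invariant under rotations. In the coordinate $w=z-a$, rotation by the angle $y/a$ converges locally uniformly to $w\mapsto w+\ii y$. Hence every edge limit is invariant under $\theta_y$, and so is $\si$.

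Take $f_n(w)=\chi(2w/n)$ and $c_n=\int f_n\dd\si$. Then $\|T_n\|$ is bounded by \eqref{Equation: Limit Variance}. The difference $T_n\circ\theta_y-T_n$ is the fluctuation at scale $n$ of the function $\chi(2(\cdot+\ii y/n))-\chi(2\,\cdot)$, whose $C^3$ norm is $O(|y|/n)$. It tends to zero in $L^2$, again by \eqref{Equation: Limit Variance}. So Lemma \ref{Lemma: Condition} applies.

\subsection{Step 2 - The Electric Field up to the Edge}

Fix a smooth radial probability density $\eta$ supported in $\DD(0,1)$, and let $\ka$ be the convolution of $\eta$ with $1/z$. Then $\ka$ is smooth and bounded, $\dbar\ka=\pi\eta$, and $\ka(z)=1/z$ for $|z|\geq1$. Define
\[\cE(z):=\sum_{j=1}^N\ka(z-z_j)-\bar z,\qquad
\cE_0(z):=\Big(\frac Nz-\bar z\Big)\one_{\{|z|>a\}},\qquad\cU:=\cE-\cE_0.\]
Up to complex conjugation, $\cE$ is the smoothed electric field, $\cE_0$ is its equilibrium value, and $\cU$ is its fluctuation. We have $\cU=\cE$ on $D$ and $|\cE_0|\leq2\de$. The function $\cU$ is Lipschitz, it is $O(|z|^{-2})$ at infinity, and
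\begin{align}
\label{Equation: Gauss}
\dbar\,\cU=\pi\,\eta*\Pi_N-\one_D.
\end{align}
The aim of this step is the following local law.

\begin{proposition}
\label{Proposition: Field}
For every $p\geq1$, we have $\sup_N\sup_{z\in\CC}\EE\big[|\cU(z)|^p\big]<\infty$.
\end{proposition}

The starting point is that the field is of order one next to every particle, wherever that particle lies.

\begin{lemma}
\label{Lemma: Particles}
The intensity of $\Pi_N$ is at most $C\ee^{-\be\de(z)^2/2}$. Moreover, there are random variables $Y_1,\ldots,Y_N\geq1$ such that
\[\sup_{|z-z_i|\leq2}|\cE(z)|\leq Y_i,\qquad\Pi_N\big(\DD(z_i,4)\big)\leq Y_i,\]
and, for all $p\geq1$ and $z\in\CC$,
\begin{align}
\label{Equation: Y Moments}
\EE\bigg[\sum_{i:\,|z_i-z|\leq1}Y_i^p\bigg]\leq C_p\,\om(z).
\end{align}
\end{lemma}

This does not exclude large empty regions, where the field could be large. In such regions $\cE$ is harmonic, so maximum principles are available. The first one bounds the field in the droplet by the field on the edge. At depth $x$, only edge values larger than $x$ contribute.

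\begin{lemma}
\label{Lemma: Interior}
Let $|z|<a$ and $x=a-|z|$, and let $\mathrm{hm}_z$ be the harmonic measure on $\partial D$ seen from $z$. There is a random variable $M(z)\geq0$, with $\EE[M(z)^p]\leq C_p$ for all $p\geq1$, such that
\[|\cE(z)|^2\leq M(z)+\int_{\partial D}\big(|\cE|^2-x^2\big)_+\dd\,\mathrm{hm}_z.\]
\end{lemma}

The second one goes in the opposite direction. Consider the tangential field
\[\tau(z):=\frac1a\Im\big(z\,\cE(z)\big),\]
which vanishes at infinity. Its size on the edge is bounded by its size inside the droplet. Together with Lemma \ref{Lemma: Interior}, this gives an estimate with an arbitrarily small prefactor.

\begin{lemma}
\label{Lemma: Tangential}
For every even integer $p\geq4$ and every $K\geq1$,
\[\EE\big[|\tau(a)|^p\big]\leq2K^{2-p}\,\EE\big[|\cE(a)|^p\big]+C_pK^2.\]
\end{lemma}

Outside the droplet there are few particles, so $\cU$ is almost holomorphic. Its tangential component therefore controls its normal component.

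\begin{lemma}
\label{Lemma: Riesz}
For every even integer $p\geq4$,
\begin{align}
\label{Equation: Riesz}
\EE\big[|\cE(a)|^p\big]&\leq C_p\big(1+\EE\big[|\tau(a)|^p\big]\big),\\
\label{Equation: Exterior}
\sup_{|z|>a}\EE\big[|\cU(z)|^p\big]&\leq\EE\big[|\cE(a)|^p\big]+C_p.
\end{align}
\end{lemma}

These lemmas imply Proposition \ref{Proposition: Field}. For fixed $N$, the variable $\cE(a)$ is bounded, so its moments are finite. Insert Lemma \ref{Lemma: Tangential} into \eqref{Equation: Riesz}, and choose $K$ so large that the coefficient of $\EE[|\cE(a)|^p]$ on the right is at most $\frac12$. This gives $\EE[|\cE(a)|^p]\leq C_p$. By rotational symmetry the same bound holds at every point of $\partial D$. Lemma \ref{Lemma: Interior} and Jensen's inequality extend it to $D$, and \eqref{Equation: Exterior} extends it to $D^c$.

\subsection{Step 3 - Ward Identity and Conclusion}

For a compactly supported Lipschitz function $\phi:\CC\to\CC$, let
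\[[\phi]:=\int_\CC\operatorname*{ess\,sup}_{\DD(z,4)}|\nabla\phi|\dd z.\]
Applied directly, Proposition \ref{Proposition: Field} bounds $\int_D\phi\,\cU$ in terms of $\int|\phi|$. A Ward identity gains one derivative.

\begin{lemma}
\label{Lemma: Ward}
For every such $\phi$, we have $\big\|\int_D\phi\,\cU\dd z\big\|\leq C[\phi]$.
\end{lemma}

By \eqref{Equation: Gauss}, a linear statistic at scale $R$ is essentially an integral of this form, with $\phi$ of size $1/R$ on an area $R^2$. In that case $[\phi]=O(1)$. This leads to Theorem \ref{Theorem: Variance}; test functions that cross the edge need an additional argument, given in Section \ref{Section: Variance}. Theorem \ref{Theorem: Main}(1) then follows from Step 1. Theorem \ref{Theorem: Main}(2) follows by applying Theorem \ref{Theorem: Variance} to the logarithmic kernel on dyadic annuli, as we show in Section \ref{Section: DLR}.

\section{Technical Results}
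\label{Section: Technical}

\subsection{Proof of Lemma \ref{Lemma: Condition}}

We work on the space of configurations. After passing to a subsequence, $T_n$ converges weakly in $L^2$ to some $T$. Composition with $\theta_y$ is a linear isometry of $L^2$, so the second hypothesis gives $T\circ\theta_y=T$ almost surely for each $y$.

We claim that $T$ is almost surely a function of $\Pi|_{B^c}$. Given $\eps>0$, choose a compact set $\Lambda$ and a bounded measurable function $g$ with $\|T-g(\Pi|_\Lambda)\|\leq\eps$. By invariance, $\|T-g((\theta_y\Pi)|_\Lambda)\|\leq\eps$ for every $y$. Replacing $\Pi$ by $\Pi|_{B^c}$ changes $g((\theta_y\Pi)|_\Lambda)$ only if $\Pi$ has a point in $B\cap(\Lambda-\ii y)$. Since $\Pi(B)<\infty$, the probability of this event tends to zero as $y\to\infty$. Thus $T$ is an $L^2$ limit of functions of $\Pi|_{B^c}$, and the claim follows.

We now average as in \cite{HS,GGLL}. The variables $X_n:=T_n-T$ are bounded in $L^2$, and $\EE[X_mX_n]\to0$ as $n\to\infty$ for each $m$. Choose $n_1<n_2<\cdots$ so that $|\EE[X_{n_j}X_{n_k}]|\leq1/k$ whenever $j<k$. Then
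\[\bigg\|\frac1m\sum_{k=1}^mX_{n_k}\bigg\|^2\leq\frac{\sup_n\|X_n\|^2+2}m\longrightarrow0.\]
Also, $\int_Bf_n\dd\Pi\to\Pi(B)$ almost surely. Therefore
\[\Pi(B)=T+\lim_{m\to\infty}\frac1m\sum_{k=1}^m\Big(c_{n_k}-\int_{B^c}f_{n_k}\dd\Pi\Big)\]
in probability, and almost surely along a subsequence. The right-hand side is a function of $\Pi|_{B^c}$.

\subsection{Proof of Lemma \ref{Lemma: Particles}}

Fix $i$ and let $P(z):=\prod_{j\neq i}(z-z_j)$. Given the other particles, $z_i$ has a density $q(z)$ proportional to $|P(z)|^\be\ee^{-\be|z|^2/2}$. When $P(z)\neq0$, define
\[g_z(h):=\frac{P(z+h)}{P(z)}\ee^{-\bar zh},\qquad L(z):=\max_{|h|\leq8}\log|g_z(h)|,\qquad L_i:=L(z_i).\]
The function $g_z$ is entire and $g_z(0)=1$, so $L\geq0$. We have
\[q(z+h)=q(z)\,|g_z(h)|^\be\,\ee^{-\be|h|^2/2}.\]
Apply the sub-mean-value inequality to $|g_z|^\be$ on the unit disc around a point where the maximum is attained. This gives
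\begin{align}
\label{Equation: Submean}
q(z)\,\ee^{\be L(z)}\leq C\int_{\DD(z,9)}q.
\end{align}
Integrating over a unit disc, taking expectations and summing over $i$, we get
\begin{align}
\label{Equation: L Moments}
\EE\bigg[\sum_{i:\,|z_i-z|\leq1}\ee^{\be L_i}\bigg]\leq C\,\EE\big[\Pi_N(\DD(z,10))\big].
\end{align}

\subsubsection{Deterministic Consequences of a Bound on $L_i$}

Let $g=g_{z_i}$. Its zeros are $h_j=z_j-z_i$ for $j\neq i$. By Jensen's formula on $\DD(0,8)$, the number $n_i$ of zeros in $\DD(0,4)$ satisfies
\begin{align}
\label{Equation: Jensen}
n_i\log2\leq L_i.
\end{align}
Consider the Blaschke product
\[b(h):=\prod_{|h_j|<4}\frac{4(h-h_j)}{16-\bar h_jh}.\]
The function $L_i-\log|g/b|$ is harmonic and nonnegative on $\DD(0,4)$, and its value at $0$ is at most $L_i$. By Harnack's inequality its gradient is at most $CL_i$ for $|h|\leq2$. Computing the logarithmic derivative of $g/b$, we find
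\[\bigg|\sum_{|h_j|\geq4}\frac1{h-h_j}-\bar z_i\bigg|\leq CL_i+\frac{n_i}2,\qquad|h|\leq2.\]
The expression inside the modulus differs from $\cE(z_i+h)$ by $\bar h$ and by $n_i+1$ values of the bounded function $\ka$. Hence the two pathwise bounds of the lemma hold with $Y_i:=C(1+L_i)$.

\subsubsection{The Intensity}

Let $m:=\sup_z\EE[\Pi_N(\DD(z,1))]$, so that $0<m\leq N$. If a unit disc contains $n$ particles, each of them has $L_i\geq(n-1)\log2$ by \eqref{Equation: Jensen}. Thus \eqref{Equation: L Moments} gives $\EE[n2^{\be(n-1)}]\leq Cm$. The function $n\mapsto n2^{\be(n-1)}$ is convex on $[0,\infty)$. Jensen's inequality and a supremum over discs give $m2^{\be(m-1)}\leq Cm$, so $m\leq C$. By \eqref{Equation: Submean}, the intensity $\rho(z)=N\EE[q(z)]$ is bounded by $C$.

Next, $q(z)\ee^{\be|z|^2/2}|z|^{-\be(N-1)}$ is proportional to $\prod_{j\neq i}|1-z_j/z|^\be$. It is therefore bounded and subharmonic in $D^c$, and it is at most its Poisson integral over $\partial D$. Taking expectations, we obtain $\rho\leq C\ee^{-\be\zeta}$, where
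\begin{align}
\label{Equation: Zeta}
\zeta(z):=\Big(\frac{|z|^2-N}2-N\log\frac{|z|}a\Big)\one_{\{|z|>a\}}\geq\frac{\de(z)^2}2.
\end{align}
The right-hand side of \eqref{Equation: L Moments} is thus at most $C\om(z)$, which proves \eqref{Equation: Y Moments}.

\begin{notation}
For the rest of the paper, let
\[S(z):=\sum_{i:\,|z_i-z|\leq1}Y_i.\]
We have $|\cE(z)|\leq S(z)$ whenever $S(z)>0$. The function $\eta*\Pi_N$ and its gradient are at most $CS$. The number of terms in $S(z)$ is at most the largest term, so \eqref{Equation: Y Moments} gives
\begin{align}
\label{Equation: S Moments}
\EE[S(z)^p]\leq C_p\,\om(z).
\end{align}
For $h\geq0$, let $h^*(z)$ be the supremum of $h$ over the closed unit disc around $z$. Then $h(z_i)\leq\pi^{-1}\int_{\DD(z_i,1)}h^*$, and so
\begin{align}
\label{Equation: Sums}
\EE\Big[\sum_iY_i^ph(z_i)\Big]\leq C_p\int h^*\om\dd z,\qquad\Big\|\sum_iY_ih(z_i)\Big\|\leq C\int h^*\om^{1/2}\dd z.
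\end{align}
The second bound uses Minkowski's inequality.
\end{notation}

\subsection{Proof of Lemma \ref{Lemma: Interior}}

Let
\[M(z):=\max\big\{Y_i^2:|z_i-z|\leq1+Y_i\big\},\]
with $\max\emptyset=0$. By \eqref{Equation: Sums},
\[\EE[M(z)^p]\leq\EE\bigg[\sum_iY_i^{2p}\Big(\frac{2+Y_i}{1+|z_i-z|}\Big)^3\bigg]\leq C_p.\]
Consider the function
\[v(\xi):=|\cE(\xi)|^2-|\xi-z|^2-M(z).\]
If $|\xi-z_i|\leq1$, then $|\cE(\xi)|\leq Y_i$, and either $Y_i^2\leq M(z)$ or $|\xi-z|>Y_i$. So $v\leq0$ on the closed unit discs around the particles. Off these discs, $\cE$ is harmonic and $\dbar\cE=-1$. There we have
\[\Delta v=4|\partial\cE|^2+4|\dbar\cE|^2-4\geq0.\]
It follows that $v_+$ is subharmonic on $\CC$, whence $v(z)\leq\int_{\partial D}v_+\dd\,\mathrm{hm}_z$. Since $|\xi-z|\geq x$ on $\partial D$, this proves the lemma.

\subsection{Proof of Lemma \ref{Lemma: Tangential}}

We first record a form of Green's formula. Let $0<r<s$, and let $v$ be smooth on $\{|z|\geq r\}$, with $\Delta v$ integrable and $\nabla v=o(1/|z|)$ at infinity. Write $\langle v\rangle_t$ for the mean of $v$ on the circle of radius $t$. Then $2\pi t\frac{\mathrm d}{\mathrm dt}\langle v\rangle_t=-\int_{|z|>t}\Delta v$, and hence
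\begin{align}
\label{Equation: Green}
\langle v\rangle_s\leq\langle v\rangle_r+\frac1{2\pi}\int_{|z|>r}\log\Big(\frac{\min(|z|,s)}r\Big)(\Delta v)_-\dd z.
\end{align}
By rotational symmetry, the laws of $\tau(z)$, $|\cE(z)|$ and $z\,\cU(z)$ depend only on $|z|$.

We claim that for all $t\geq1$, $K\geq1$ and $\ell\geq1$,
\begin{align}
\label{Equation: Levels}
\EE\big[(\tau(a)^2-t^2)_+\big]\leq\EE\big[(|\cE(a)|^2-K^2t^2)_+\big]+C_\ell K^2t^{2-\ell}.
\end{align}
To prove it, note that
\[\tau(z)=\frac1a\Im\Big(z\sum_j\ka(z-z_j)\Big).\]
So $\tau$ is smooth, tends to zero at infinity, and is harmonic off the closed unit discs around the particles. On these discs,
\begin{align}
\label{Equation: Tau Bounds}
|\tau|+|\Delta\tau|\leq C(1+\de)S.
\end{align}
Put $x:=Kt$. We distinguish two cases.

Suppose first that $x\leq a/2$. Apply \eqref{Equation: Green} with $r=a-x$ and $s=a$ to $v=\psi(\tau)$. Here $\psi$ is a smooth convex approximation of $y\mapsto(y^2-t^2)_+$ that vanishes on $[-t,t]$ and satisfies $|\psi'(y)|\leq2|y|$. The function $v$ has compact support. By convexity, \eqref{Equation: Tau Bounds} and \eqref{Equation: S Moments},
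\[\EE[(\Delta v)_-]\leq2\,\EE\big[|\tau\Delta\tau|\one_{\{|\tau|>t\}}\big]\leq C_\ell\,t^{-\ell}(1+\de)^{\ell+2}\om.\]
The logarithm in \eqref{Equation: Green} is at most $2x/a$. The integral of $(1+\de)^{\ell+2}\om$ over $\{|z|>a-x\}$ is at most $C_\ell\,ax$, because $x\geq1$. Taking expectations and removing the smoothing, we get
\[\EE\big[(\tau(a)^2-t^2)_+\big]\leq\EE\big[(\tau(a-x)^2-t^2)_+\big]+C_\ell\,x^2t^{-\ell}.\]
We have $|\tau|\leq|\cE|$ on $D$. By Lemma \ref{Lemma: Interior}, the expectation on the right is therefore at most
\[\EE\big[(M(a-x)-t^2)_+\big]+\EE\big[(|\cE(a)|^2-x^2)_+\big].\]
The first of these two terms is at most $C_\ell\,t^{-\ell}$. This proves \eqref{Equation: Levels} in the first case.

Suppose now that $x>a/2$. The maximum principle for $\tau$ gives
\[\sup_\CC|\tau|\leq2\max_iY_i\big(1+\de(z_i)\big).\]
By \eqref{Equation: Sums}, the left-hand side of \eqref{Equation: Levels} is then at most $C_\ell Nt^{-\ell}\leq4C_\ell\,x^2t^{-\ell}$. This completes the proof of \eqref{Equation: Levels}.

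Finally, take $\ell=p+1$, multiply \eqref{Equation: Levels} by $t^{p-3}$, and integrate over $t\geq1$. With $c_p:=\frac1{p-2}-\frac1p$, we have for every $y\geq0$
\begin{align*}
\int_1^\infty(y^2-K^2t^2)_+t^{p-3}\dd t&\leq c_pK^{2-p}y^p,\\
\int_1^\infty(y^2-t^2)_+t^{p-3}\dd t&\geq c_py^p-\frac{y^2}{p-2}\geq\frac{c_p}2y^p-C_p.
\end{align*}
The lemma follows.

\subsection{Proof of Lemma \ref{Lemma: Riesz}}

For $|z|\geq a$, let $G(z):=z\,\cU(z)/a$. Then $G=O(1/|z|)$ at infinity, and $\dbar G=(\pi z/a)\,\eta*\Pi_N$. On $\partial D$ we have $|G|=|\cE|$ and $\Im G=\tau$. Stokes' theorem, applied to $G^p/z$ on $D^c$, gives
\[\langle G^p\rangle_a=-\frac pa\int_{D^c}G^{p-1}\,(\eta*\Pi_N)\dd z.\]
Where the integrand is nonzero, $|\cU|\leq S+2\de$ and $|G|\leq(1+\de)|\cU|$. By \eqref{Equation: S Moments} and rotational symmetry,
\[\big|\EE[G(a)^p]\big|\leq\frac{C_p}a\int_{D^c}(1+\de)^{2p}\om\dd z\leq C_p.\]
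Since $p$ is even, every $\xi\in\CC$ satisfies
\[|\xi|^p\leq2\Re(\xi^p)+C_p|\Im\xi|^p.\]
Indeed, on the unit circle the first term is at least $1$ near $\pm1$, and $|\Im\xi|$ is bounded below elsewhere. Taking $\xi=G(a)$ proves \eqref{Equation: Riesz}.

For \eqref{Equation: Exterior}, apply \eqref{Equation: Green} to $v=|\cU|^p$ with $r=a$ and any $s>a$. On $D^c$, convexity and \eqref{Equation: Gauss} give
\[(\Delta v)_-\leq p|\cU|^{p-1}|\Delta\cU|\leq C_p(S+2\de)^{p-1}S.\]
The logarithm in \eqref{Equation: Green} is at most $\de/a$. So the expectation of the integral is at most $C_p\,a^{-1}\int_{D^c}(1+\de)^p\om\dd z\leq C_p$.

\subsection{Proof of Lemma \ref{Lemma: Ward}}

We prove the bound for smooth $\phi$, with the radius $4$ in $[\phi]$ replaced by $3$. The general case follows by mollification. By \eqref{Equation: Gauss},
\[\tfrac12\dbar(\cU^2)=\pi\,\cU\,(\eta*\Pi_N)-\cU\one_D.\]
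Integrating against $\phi$, we obtain
\begin{align}
\label{Equation: Three Terms}
\int_D\phi\,\cU=\frac12\int\dbar\phi\;\cU^2-\pi\int\phi\,\cE_0\,(\eta*\Pi_N)+\pi\int\phi\,\cE\,(\eta*\Pi_N).
\end{align}

The first term has norm at most $C\int|\nabla\phi|$, by Minkowski's inequality and Proposition \ref{Proposition: Field} with $p=4$. The second has norm at most $C\int_{D^c}|\phi|\,\de\,\om^{1/2}$. This is also at most $C\int|\nabla\phi|$, because the arclength integral of $|\phi|$ over any circle centered at $0$ is at most $\int|\nabla\phi|$.

For the third term, introduce
\[F_i:=\sum_{j\neq i}\frac1{z_i-z_j}-\bar z_i=\frac2\be\,\partial_{z_i}\log p_N\qquad\text{and}\qquad h(z):=\sup_{\DD(z,2)}|\nabla\phi|.\]
Lemma \ref{Lemma: Particles} gives
\[\int\phi\,\cE\,(\eta*\Pi_N)=\sum_i\phi(z_i)(\eta*\cE)(z_i)+O\Big(\sum_iY_ih(z_i)\Big).\]
The function $k(z):=(\eta*\ka)(z)-1/z$ is odd, vanishes for $|z|\geq2$, and is at most $1/|z|$ in modulus. Also $(\eta*\ka)(0)=0$. Therefore
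\begin{align*}
\sum_i\phi(z_i)\big((\eta*\cE)(z_i)-F_i\big)&=\sum_{i<j}\big(\phi(z_i)-\phi(z_j)\big)k(z_i-z_j)\\
&=O\Big(\sum_iY_ih(z_i)\Big).
\end{align*}
By \eqref{Equation: Sums}, these error terms have norm at most $C[\phi]$, and so does $\sum_i\partial\phi(z_i)$. It remains to bound
\[W:=\sum_i\Big(\partial\phi(z_i)+\frac\be2\phi(z_i)F_i\Big)=\frac1{p_N}\sum_i\partial_{z_i}\big(\phi(z_i)p_N\big).\]

For fixed $N$, the function $W$ is bounded, since
\[\sum_i\phi(z_i)F_i=\sum_{i<j}\frac{\phi(z_i)-\phi(z_j)}{z_i-z_j}-\sum_i\phi(z_i)\bar z_i.\]
Away from collisions it is smooth, with
\[\dbar_{z_i}W=\partial\dbar\phi(z_i)+\frac\be2\big(\dbar\phi(z_i)F_i-\phi(z_i)\big).\]
We integrate by parts in each $z_i$. Small circles around the other particles contribute nothing in the limit, because $Wp_N$ is bounded, and all the terms are integrable. This gives
\[\EE[|W|^2]=\EE\bigg[\sum_i\Big(\frac\be2|\phi|^2-\phi\,\partial\dbar\bar\phi\Big)(z_i)-\frac\be2\sum_i(\phi\,\partial\bar\phi)(z_i)\,\bar F_i\bigg].\]
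A second integration by parts shows that $-\frac\be2\EE[g(z_i)\bar F_i]=\EE[\dbar g(z_i)]$ for $g=\phi\,\partial\bar\phi$. Hence
\[\EE[|W|^2]=\EE\bigg[\sum_i\Big(\frac\be2|\phi|^2+|\dbar\phi|^2\Big)(z_i)\bigg]\leq C\int\big(|\phi|^2+|\nabla\phi|^2\big).\]
The Sobolev inequality gives $\int|\phi|^2\leq C(\int|\nabla\phi|)^2$, and we have $\sup|\nabla\phi|\leq C[\phi]$. Thus $\|W\|\leq C[\phi]$, and the lemma follows from \eqref{Equation: Three Terms}.

\subsection{Proof of Theorem \ref{Theorem: Variance}}
\label{Section: Variance}

Assume that $\|f\|_{C^3}\leq1$, and write $f_R:=f((\cdot-z_0)/R)$. We may suppose that $R\leq a$. Indeed, if $R>a$, a partition of unity splits $f_R$ into a bounded number of test functions at scale $a$ and a bounded function that vanishes on $\DD(0,2a)$. The fluctuation of the latter has bounded norm by \eqref{Equation: Sums}.

Let $\nu:=\eta*\Pi_N-\si_N$, a signed measure of total mass zero. Since $\eta$ is radial,
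\[|\eta*f_R-f_R|\leq CR^{-2}\one_{\DD(z_0,2R)}.\]
So \eqref{Equation: Sums} gives $\|\Fl_N(f_R)-\int f_R\dd\nu\|\leq C$, and it suffices to bound $\int f_R\dd\nu$.

\subsubsection{Harmonic Extension}

Let $H$ be the harmonic function in $D$ that equals $f_R$ on $\partial D$. Write $H=m+A+\bar A$, where $m=H(0)$ and $A$ is holomorphic with $A(0)=0$. For $z\in D$ and $k=1,2$,
\begin{align}
\label{Equation: Extension}
|\nabla^kf_R(z)|+|\nabla^kH(z)|\leq\frac{CR}{(R+|z-z_0|)^{k+1}}.
\end{align}
For $|z-z_0|\geq2R$, this follows by differentiating the Cauchy integral
\[m+A(z)=\frac1{2\pi\ii}\oint_{\partial D}\frac{f_R(\xi)}{\xi-z}\dd\xi,\]
whose integrand is supported on an arc of length at most $2\pi R$. For $|z-z_0|<2R$, it follows from $|H|\leq1$ and the Schauder estimates up to the boundary \cite[Chapter 6]{GT}. These are applied after rescaling by $R$, when the boundary has curvature at most $1$ and the boundary data are bounded in $C^3$.

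Let $z^*:=N/\bar z$ be the reflection of $z$ in $\partial D$, and define
\[g(z):=\begin{cases}f_R(z)-m+\overline{A(z)}-A(z)&\text{if }z\in D,\\[2pt]2\,\overline{A(z^*)}&\text{if }z\notin D.\end{cases}\]
The two expressions agree on $\partial D$. So $g$ is Lipschitz, it is holomorphic in $D^c$, and it is $O(1/|z|)$ at infinity. In $D$ we have $\dbar g=\phi_0:=\dbar(f_R+H)$. The function $\tilde f:=m+\Re g$ equals $f_R$ on $D$ and equals $H(z^*)$ on $D^c$. By \eqref{Equation: Gauss} and an integration by parts,
\begin{align}
\label{Equation: Representation}
\int f_R\dd\nu=-\frac1\pi\Re\int_D\phi_0\,\cU\dd z+\int_{D^c}(f_R-\tilde f)\,(\eta*\Pi_N)\dd z.
\end{align}

\subsubsection{Bounds on the Two Terms}

Extend $\phi_0$ to $\CC$ by setting
\[\phi(z):=(2-|z|/a)_+\,\phi_0(z^*),\qquad z\notin D.\]
Reflection is uniformly bi-Lipschitz on $\{a\leq|z|\leq2a\}$. Since $1\leq R\leq a$, \eqref{Equation: Extension} gives
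\[[\phi]\leq C\int_D\bigg(\frac R{(R+|z-z_0|)^3}+\frac1a\cdot\frac R{(R+|z-z_0|)^2}\bigg)\dd z\leq C+C\,\frac Ra\log\frac{2a}R\leq C.\]
By Lemma \ref{Lemma: Ward}, the first term in \eqref{Equation: Representation} has bounded norm.

For $z\notin D$, let $\hat z:=az/|z|$. Both $z$ and $z^*$ lie within distance $\de=\de(z)$ of $\hat z$, and $f_R(\hat z)=H(\hat z)$. We use the bound $|\nabla f_R|\leq CR^{-1}\one_{\DD(z_0,R)}$ on the segment from $\hat z$ to $z$, and \eqref{Equation: Extension} on the segment from $\hat z$ to $z^*$. This gives
\[|f_R(z)-\tilde f(z)|\leq C\,\de(1+\de)^2\,\frac R{(R+|\hat z-z_0|)^2}.\]
The last factor has a bounded arclength integral over $\partial D$. By Minkowski's inequality and \eqref{Equation: S Moments}, the second term in \eqref{Equation: Representation} has norm at most
\[C\int_0^\infty s(1+s)^3\,\ee^{-\be s^2/8}\dd s\leq C.\]
This proves the theorem, and with it Theorem \ref{Theorem: Main}(1).

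\subsection{Proof of Theorem \ref{Theorem: Main}(2)}
\label{Section: DLR}

We first take $B=\DD(0,r)$ with $r\geq1$. Let $\tilde\si_N$ be the translate of $\si_N$ by $-a$. Define $V_{B,N}^k$ by \eqref{Equation: Potential}, with $(\Re w)_+^2$, $\si$ and $\Pi$ replaced by $\zeta(a+w)$, $\tilde\si_N$ and $\widetilde\Pi_N$. Here $\zeta$ is the function in \eqref{Equation: Zeta}. For each configuration, $V_{B,N}^k$ is eventually independent of $k$; call its final value $V_{B,N}$. We have
\[\frac{|z|^2}2=\zeta(z)+\int\log|z-v|\dd\si_N(v)+\text{constant}.\]
Hence, by \eqref{Equation: Gas}, the conditional law of $\widetilde\Pi_N|_B$ given $\widetilde\Pi_N|_{B^c}$ is \eqref{Equation: DLR} with the potential $V_{B,N}$.

\subsubsection{Convergence of the Potential}

Let $2^k\geq4r$ and
\[\chi_k(v):=\chi(2^{-k-1}v)-\chi(2^{-k}v).\]
This function is supported in $\{2^{k-1}\leq|v|\leq2^{k+1}\}$. Expanding the logarithm, we have for $w\in B$
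\[V_{B,N}^{k+1}(w)-V_{B,N}^k(w)=\Re\sum_{j\geq1}\frac{w^j}j\int\chi_k(v)\,v^{-j}\dd(\widetilde\Pi_N-\tilde\si_N)(v).\]
After rescaling by $2^{k+1}$, the function $\chi_k(v)v^{-j}$ has $C^3$ norm at most $Cj^32^{-(k-1)j}$. Theorem \ref{Theorem: Variance} therefore gives
\begin{align}
\label{Equation: Increments}
\Big\|\sup_B\big|V_{B,N}^{k+1}-V_{B,N}^k\big|\Big\|\leq C\sum_{j\geq1}j^2\,(r2^{1-k})^j\leq Cr2^{-k}.
\end{align}
By \eqref{Equation: Limit Variance}, the same bound holds for $V_B^k$. It is summable in $k$, which proves the asserted uniform convergence.

\subsubsection{Passage to the Limit}

For a potential $V$, let $Q[V]$ be the Markov kernel that keeps the configuration outside $B$, keeps the number $n$ of points in $B$, and resamples those points from \eqref{Equation: DLR} with the potential $V$. If two potentials differ by at most $\eps$ on $B$, the resampled laws differ by at most $2\be n\eps$ in total variation.

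Let $\Phi$ be a continuous function of the configuration with $|\Phi|\leq1$. The law of $\widetilde\Pi_N$ is invariant under $Q[V_{B,N}]$, and $\|\widetilde\Pi_N(B)\|\leq Cr^2$. So \eqref{Equation: Increments} and the Cauchy--Schwarz inequality give
\begin{align}
\label{Equation: Approximate DLR}
\Big|\EE\big[\Phi(\widetilde\Pi_N)\big]-\EE\big[Q[V_{B,N}^k]\Phi(\widetilde\Pi_N)\big]\Big|\leq Cr^32^{-k}.
\end{align}

Fix $k$. As $N\to\infty$, we have $\zeta(a+w)\to(\Re w)_+^2$ uniformly on $B$, and the integral against $\tilde\si_N$ converges uniformly on $B$ to the integral against $\si$. Suppose that configurations $\mu_N$ converge vaguely to a configuration $\mu$ with no point on $\partial B$. Then $\mu_N(B)=\mu(B)$ for large $N$. The corresponding weights $\ee^{-\be V_{B,N}^k}$ converge uniformly on $B$ to the positive function $\ee^{-\be V_B^k}$. It follows that
\[Q[V_{B,N}^k]\Phi(\mu_N)\longrightarrow Q[V_B^k]\Phi(\mu).\]
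The process $\Pi$ has bounded intensity, so it almost surely has no point on $\partial B$. By the continuous mapping theorem, we may let $N\to\infty$ in \eqref{Equation: Approximate DLR} along the subsequence that defines $\Pi$. Letting $k\to\infty$ afterwards, we obtain
\[\EE[\Phi(\Pi)]=\EE\big[Q[V_B]\Phi(\Pi)\big].\]

Thus the law of $\Pi$ is invariant under $Q[V_B]$. This kernel depends only on the pair $(\Pi|_{B^c},\Pi(B))$ and leaves that pair unchanged. It is therefore the conditional law of $\Pi$ given the pair. By part (1), the second entry of the pair is a function of the first. This proves part (2) for discs centered at the origin.

Finally, let $B$ be any bounded Borel set, and choose such a disc $B'\supset B$. Almost surely $0$ is not a point of $\Pi$, and for all large $k$
\[V_B^k(w)=V_{B'}^k(w)-\int_{B'\setminus B}\log\Big|1-\frac wv\Big|\dd\Pi(v).\]
This gives the convergence of $V_B^k$. Conditioning the density \eqref{Equation: DLR} for $B'$ on the points in $B'\setminus B$ gives the density \eqref{Equation: DLR} for $B$. The proof of Theorem \ref{Theorem: Main} is complete.

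\begin{thebibliography}{99}

\bibitem{A} Y. Ameur, \emph{A localization theorem for the planar Coulomb gas in an external field}, Electron. J. Probab. 26 (2021).

\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. 43 (2015).

\bibitem{AKM} Y. Ameur, N.-G. Kang and N. Makarov, \emph{Rescaling Ward identities in the random normal matrix model}, Constr. Approx. 50 (2019).

\bibitem{AR} Y. Ameur and J. L. Romero, \emph{The planar low temperature Coulomb gas: separation and equidistribution}, Rev. Mat. Iberoam. 39 (2023).

\bibitem{AS} S. Armstrong and S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. 49 (2021).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, \emph{The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem}, Adv. Theor. Math. Phys. 23 (2019).

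\bibitem{CFTW} T. Can, P. J. Forrester, G. T\'ellez and P. Wiegmann, \emph{Singular behavior at the edge of Laughlin states}, Phys. Rev. B 89 (2014).

\bibitem{CSA} G. Cardoso, J.-M. St\'ephan and A. G. Abanov, \emph{The boundary density profile of a Coulomb droplet. Freezing at the edge}, J. Phys. A 54 (2021).

\bibitem{DHLM} D. Dereudre, A. Hardy, T. Lebl\'e and M. Ma\"ida, \emph{DLR equations and rigidity for the Sine-beta process}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{FH} P. J. Forrester and G. Honner, \emph{Exact statistical properties of the zeros of complex random polynomials}, J. Phys. A 32 (1999).

\bibitem{GGLL} P. Y. Gaudreau Lamarre, P. Ghosal, W. Li and Y. Liao, \emph{Number rigidity of the stochastic Airy operator}, arXiv preprint (2021).

\bibitem{GP} S. Ghosh and Y. Peres, \emph{Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues}, Duke Math. J. 166 (2017).

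\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{HS} A. E. Holroyd and T. Soo, \emph{Insertion and deletion tolerance of point processes}, Electron. J. Probab. 18 (2013).

\bibitem{L} T. Lebl\'e, \emph{DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP}, arXiv:2410.04958.

\bibitem{LS} T. Lebl\'e and S. Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. 28 (2018).

\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, American Mathematical Society, 2012.

\bibitem{RV} B. Rider and B. Vir\'ag, \emph{The noise in the circular law and the Gaussian free field}, Int. Math. Res. Not. (2007).

\bibitem{S} S. Serfaty, \emph{Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature}, Ann. Inst. Henri Poincar\'e Probab. Stat. 59 (2023).

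\bibitem{T1} E. Thoma, \emph{Overcrowding and separation estimates for the Coulomb gas}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{T2} E. Thoma, \emph{A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits}, arXiv preprint (2025).

\end{thebibliography}

\end{document}
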